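\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\price}{price}

\title{The Approximation Barrier in Entrywise $\ell_1$ Low-Rank Approximation}
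\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Song, Woodruff, and Zhong~\cite{swz} gave the first provable algorithms for
entrywise $\ell_1$ low-rank approximation. Their ratio grows polynomially with
the rank, which leaves open whether a constant ratio can be achieved in
polynomial time. We show that it cannot, unless
$\mathrm{NP}\subseteq\mathrm{BPP}$. More precisely, fix a rational $p\in(0,2)$
and $\eps\in(0,1)$. Given $A\in\Q^{n\times d}$ with $n\geq d$ and a rank $r$, it
is NP-hard under randomized reductions to find $X$ with
\[
    \rank X\leq r
    \quad\text{and}\quad
    \norm{A-X}_p\leq 2^{(\log n)^{1-\eps}}\min_{\rank Y\leq r}\norm{A-Y}_p .
\]
For $p=1$, earlier lower bounds excluded only ratios $1+o(1)$. For $1<p<2$,
arbitrary constant ratios had been excluded under the Small-Set Expansion
Hypothesis. Our bound persists when the output rank may exceed $r$ by
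$r^{1-\gamma}$. Under the Small-Set Expansion Hypothesis, we also exclude
every constant ratio for $p=1$ when the permitted excess is a small constant
fraction of $r$.

The last result adapts an averaging argument that Lin,
Mirrokni, and Woodruff~\cite{lmw} used for sparse least squares.
\end{abstract}

\section{Introduction}

Low-rank approximation replaces a data matrix by a nearby matrix of prescribed
rank. When distance is measured in the Frobenius norm, the singular value
decomposition gives an optimal answer, but a few corrupted entries can move that
answer a long way. The standard robust alternative is
\begin{equation}
    \min_{\rank X\leq r}\norm{A-X}_p,
    \qquad
    \norm{E}_p=\Bigl(\sum_{i,j}|E_{ij}|^p\Bigr)^{1/p},
    \label{eq:objective}
\end{equation}
with $p<2$. The principal case is $p=1$, a basic formulation of robust principal
component analysis. It is NP-hard to solve exactly, already for
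$r=1$~\cite{gv}. We ask how well it can be approximated when $r$ is part of the
input.

For $p=1$, the known upper and lower bounds are far apart. Song, Woodruff, and
Zhong obtain the ratio $\operatorname{poly}(r)\log d$ in polynomial time. Under
the Exponential Time Hypothesis, they exclude the ratio $1+1/\log^{1+c}(nd)$ for
each fixed $c>0$~\cite{swz}. To our knowledge, even a polynomial-time
approximation scheme had not been ruled out.

For $1<p<2$, Ban, Bhattiprolu, Bringmann, Kolev, Lee, and Woodruff exclude all
constant ratios under the Small-Set Expansion Hypothesis (SSEH)~\cite{ban}.
Their instances have $r=d-1$. Such instances cannot be hard at $p=1$, because a
best-fit hyperplane in $\ell_1$ can be found by linear programming~\cite{bd}.

\subsection{Our result}

We prove hardness within an almost polynomial factor throughout the range
$0<p<2$.

\begin{theorem}[Main theorem]
\label{thm:main}
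Assume $\mathrm{NP}\nsubseteq\mathrm{BPP}$. Fix a rational $p\in(0,2)$ and
constants $\eps,\gamma\in(0,1)$. No randomized polynomial-time algorithm, given
$A\in\Q^{n\times d}$ with $n\geq d$ and an integer $r$, returns with probability
at least $2/3$ a rational matrix $X$ satisfying
\begin{align}
    \norm{A-X}_p&\leq 2^{(\log n)^{1-\eps}}\min_{\rank Y\leq r}\norm{A-Y}_p,
    \label{eq:error-guarantee}\\
    \rank X&\leq r+r^{1-\gamma}.
    \label{eq:rank-guarantee}
\end{align}
\end{theorem}

The corruptions in the hard instances are very sparse. In the YES case, $A$ is
the sum of a matrix of rank at most $r$ and a $\{0,1\}$-matrix with at most one
nonzero entry per row.

A stronger assumption allows the excess rank to be proportional to $r$.

\begin{theorem}[Proportional rank slack]
\label{thm:slack}
Assume the randomized exact-volume SSEH (Hypothesis~\ref{hyp:sse}). For every
$\alpha\geq1$ there is $c>0$ such that no randomized polynomial-time algorithm
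returns, with probability at least $2/3$, a rational matrix $X$ with
\[
    \norm{A-X}_1\leq\alpha\min_{\rank Y\leq r}\norm{A-Y}_1
    \qquad\text{and}\qquad
    \rank X\leq(1+c)r.
\]
\end{theorem}

Neither theorem covers $p>2$, or algorithms that may multiply the rank by a
large constant.

\subsection{Proof overview}

A matrix $X$ with $d$ columns and rank $d-k$ vanishes on a $k$-dimensional
subspace $U$. Let $q>2$ satisfy $1/p+1/q\geq1$. By H\"older's inequality, any
change that makes a row $a^\top$ vanish on $U$ has $\ell_p$ norm at least
\[
    \max_{0\neq u\in U}\frac{|\langle a,u\rangle|}{\norm{u}_q}.
\]
We call this the price of the row. Heavily weighted rows can confine $U$ to any
subspace $\cC$ that we choose. The task is then to find a $k$-dimensional
subspace of $\cC$ on which the other rows have small total price.

If $U$ is spanned by one vector $u$, the row $e_j^\top$ has price
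$|u_j|/\norm{u}_q$. Small coordinates are cheap, so fractional solutions pay only
a fractional price. When $k$ is large, each row may use its own maximizing
vector, and this changes the situation. Suppose that a coordinate is a random
linear functional of a high-dimensional block of variables. If $U$ has even
inverse-polynomial weight on that block, then $U$ typically contains a vector
whose $\ell_q$ norm is dominated by this one coordinate. Its price is then close
to one. The objective thus counts the blocks in use, almost regardless of their
magnitudes.

We apply this to a monotone formula that is an AND of clauses, each an OR of
terms, each an AND of variables. Every term $a$ receives a vector $x_a\in\R^k$,
and in every clause these vectors sum to $z/\Lambda$ for a common anchor
$z\in\R^k$. Every variable receives $N$ random functionals of the terms that
contain it, and each functional has a \emph{counting row}. A satisfying
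assignment of weight $w$ selects one term per clause. Letting $z$ vary gives a
$k$-dimensional subspace on which at most $wN$ counting rows are nonzero.

For soundness we must analyze an arbitrary subspace. Our plan resembles the one by which
Lin, Mirrokni, and Woodruff~\cite{lmw} analyze an arbitrary support in sparse
least squares. They first append ridge rows, whose purpose is to put every
possible output in a quantitatively controlled regime. They then remove a small
core from the output, on which only a trivial bound is used, and prove a strong
bound on the residual. Here the two steps take the following form.

First, $U$ might have almost no weight on the anchor, in which case the clause
equations say nothing. We append \emph{ridge rows} that read the coordinates of
the vectors $\Lambda x_a$. In the intended solution these rows are cheap, since
each nonzero one duplicates a coordinate of $z$. Conversely, any $U$ of small
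price must have a constant fraction of its trace on the anchor. The variables on
which $U$ has nonnegligible weight then satisfy the formula.

Second, $U$ is chosen after the random functionals and may be aligned with some
of them. We show that, simultaneously for all $U$, the aligned functionals form
a core of size at most $N/2$. On the residual, every counting row of a variable
with nonnegligible weight has price at least $1/2$. In~\cite{lmw} the core is
bounded by an expansion promise and the residual by a Dirichlet Cheeger
inequality. Here both bounds come from concentration of measure, so
Theorem~\ref{thm:main} needs no expansion hypothesis.

For Theorem~\ref{thm:slack}, $k$ must be a constant fraction of $d$. In that
proof we start from the same exact-volume expansion problem as~\cite{lmw}, and
we use their averaging argument to control a core that may be larger than the
promised volume.

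\subsection{Related work}

Chierichetti et al.~\cite{chier} analyze column subset selection
for~\eqref{eq:objective} at every $p\geq1$. Mahankali and Woodruff~\cite{mw}
achieve the ratio $\widetilde O(\sqrt r)$ for $p=1$ with output rank
$\widetilde O(r)$. For $0<p<2$, Ban et al.~\cite{ban} give a
$(1+\eps)$-approximation in time $n^{\operatorname{poly}(r/\eps)}$, so hardness
of approximation requires a growing rank.

The closest lower bounds are the results of~\cite{gv,swz,ban} described above.
Ban et al.\ also prove hardness within a bounded constant for $p>2$, and they
treat the $\ell_0$ objective over finite fields. For $1<p<2$,
Theorem~\ref{thm:main} replaces SSEH in their result by
$\mathrm{NP}\nsubseteq\mathrm{BPP}$ and makes the factor almost polynomial. The
paper~\cite{lmw} concerns sparse vectors under a least-squares loss and does not
consider rank constraints.

Two ingredients of our core lemma come from the geometry of Banach spaces.
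Bounds on the $\ell_2\to\ell_q$ norm of a random sign matrix go back to Bennett,
Dor, Goodman, Johnson, and Newman~\cite{bdgjn}. Testing random vectors against a
net of all linear operators is the method of Gluskin~\cite{gluskin}.

\section{Preliminaries}

All inputs and outputs are rational numbers written in binary.

\subsection{Norms and concentration}

Call $(p,q)$ \emph{admissible} if $0<p<2<q\leq\infty$ and $1/p+1/q\geq1$. For
such a pair and $a,u\in\R^d$,
\begin{equation}
    |\langle a,u\rangle|\leq\norm{a}_p\norm{u}_q,
    \qquad
    \norm{a}_2\leq\norm{a}_p,
    \qquad
    \norm{u}_q\leq\norm{u}_2\leq\sqrt d\,\norm{u}_q.
    \label{eq:norms}
\end{equation}
For matrices, $\norm{\cdot}_p$ is entrywise, $\norm{\cdot}_F$ is the Frobenius
norm, and $\norm{\cdot}_{2\to q}$ is the operator norm from $\ell_2$ to
$\ell_q$. Every subset of the unit ball of an $s$-dimensional normed space
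contains a $\xi$-net of itself with at most $(1+2/\xi)^s$ points.

Let $\sigma$ be a vector of independent uniform signs. The fourth moment bound
$\E\langle g,\sigma\rangle^4\leq3\norm{g}_2^4$ gives
\begin{equation}
    \bigl(\E|\langle g,\sigma\rangle|^q\bigr)^{1/q}\leq2\norm{g}_2
    \qquad(2\leq q\leq4).
    \label{eq:khintchine}
\end{equation}
We also use Talagrand's inequality, in its standard form centered at the mean.

\begin{theorem}[Convex concentration~\cite{talagrand,ledoux}]
\label{thm:concentration}
There are absolute constants $C_0,c_0>0$ such that every convex $L$-Lipschitz
function $h$ on Euclidean space satisfies, for all $t>0$,
\[
    \Pr\bigl(|h(\sigma)-\E h(\sigma)|>t\bigr)\leq C_0\exp(-c_0t^2/L^2).
\]
In particular, $\operatorname{Var}h(\sigma)\leq C_0L^2/c_0$.
\end{theorem}

\subsection{Monotone formulas and exact-volume SSEH}

A \emph{depth-three monotone formula} on variables $\zeta_1,\ldots,\zeta_\nu$ has
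the form
\[
    \Psi=\bigwedge_{c}\ \bigvee_{a\in\cT_c}\ \bigwedge_{i\in a}\zeta_i .
\]
Each clause $c$ has a nonempty family $\cT_c$ of terms, and each term is a
nonempty subset of $[\nu]$. Let $\cT$ be the disjoint union of the families
$\cT_c$. We assume that every variable occurs. The \emph{size} $m$ of $\Psi$ is
one plus the number of variable occurrences, so $\nu\leq m$ and $|\cT|+1\leq m$.
Write $\opt(\Psi)$ for the least number of true variables in a satisfying
assignment. Then $1\leq\opt(\Psi)\leq\nu$.

\begin{theorem}[Dinur and Safra~\cite{ds}]
\label{thm:ds}
Fix $\eps'\in(0,1)$ and put $g(m)=2^{(\log m)^{1-\eps'}}$. Given a depth-three
monotone formula $\Psi$ of size $m$ and an integer $w\geq1$, it is NP-hard to
distinguish $\opt(\Psi)\leq w$ from $\opt(\Psi)>g(m)w$.
\end{theorem}

The remaining definitions are needed only in Section~\ref{sec:slack}. A weighted
regular graph on $V$ is a symmetric nonnegative rational matrix $W$ with unit
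row sums. For $S\subseteq V$, put $I(S)=\one_S^\top W\one_S$. The hypothesis of
Raghavendra and Steurer~\cite{rs,rst}, in the randomized form used
in~\cite{lmw}, reads as follows.

\begin{hypothesis}[Randomized exact-volume SSEH]
\label{hyp:sse}
For each $\eta\in(0,1/2)$ there is a rational $\delta\in(0,\eta]$ such that no
randomized polynomial-time algorithm separates the following cases with success
probability $2/3$, on weighted regular graphs for which $k=\delta|V|$ is an
integer:
\begin{align*}
    \textnormal{YES:}\quad
    &I(S)\geq(1-\eta)k\ \text{ for some $S$ of size $k$};\\
    \textnormal{NO:}\quad
    &I(S)\leq\eta k\ \text{ for all $S$ of size $k$}.
\end{align*}
\end{hypothesis}

\section{Formula-to-matrix construction}
\label{sec:construction}

\subsection{From ranks to kernels}

Fix an admissible pair $(p,q)$, a nonzero rational matrix $R$ with $d$ columns
and rows $R_j$, and a subspace $\cC\subseteq\R^d$ given by rational equations.

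\begin{definition}[Price]
For a nonzero subspace $U\subseteq\R^d$, set
\[
    \rho_j(U)=\max_{0\neq u\in U}\frac{|\langle R_j,u\rangle|}{\norm{u}_q},
    \qquad
    \price(U)=\sum_j\rho_j(U)^p .
\]
\end{definition}

Let $\Pi$ be the orthogonal projector onto $\cC$. It is rational and can be
computed in polynomial time. Choose an integer $M\geq2\sqrt d\,\norm{R}_p$ of
polynomial bit length, and define
\begin{equation}
    A(R,\cC)=\begin{pmatrix}R\\ M(I-\Pi)\end{pmatrix}.
    \label{eq:matrix}
\end{equation}

\begin{lemma}[Kernel reduction]
\label{lem:kernel}
Let $A=A(R,\cC)$.
\begin{enumerate}
    \item If $R-E$ vanishes on a $k$-dimensional subspace of $\cC$, then some
    $X$ of rank at most $d-k$ has $\norm{A-X}_p=\norm{E}_p$.
    \item Let $k'>0$ and $\Xi\leq\norm{R}_p^p$. If $\price(U)\geq\Xi$ for every
    subspace $U\subseteq\cC$ of dimension at least $k'$, then every $X$ of rank
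    at most $d-k'$ has $\norm{A-X}_p^p\geq\Xi/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part, subtract $E$ from the upper block of $A$. The lower block
already vanishes on $\cC$.

For the second, put $E=A-X$ and $\Delta=\norm{E}_p$. We may assume
$\Delta\leq\norm{R}_p$, since otherwise the claim is immediate. Then
$\theta=\Delta/M$ satisfies $2\theta\sqrt d\leq\Delta/\norm{R}_p\leq1$.

Let $u\in\ker X$ and $u'=\Pi u$. We have $Au=Eu$ and $\norm{E}_F\leq\Delta$, so
the lower block gives $\norm{u-u'}_2\leq\theta\norm{u}_2$. As $\theta\leq1/2$, it
follows that $\norm{u}_2\leq2\norm{u'}_2$. Hence $U=\Pi(\ker X)$ has dimension at
least $k'$. By~\eqref{eq:norms},
\[
    \norm{u-u'}_q\leq2\theta\sqrt d\,\norm{u'}_q
    \leq\frac{\Delta}{\norm{R}_p}\norm{u'}_q,
    \qquad\text{and so}\qquad
    \norm{u}_q\leq2\norm{u'}_q .
\]
For each row of the upper block,
$\langle R_j,u'\rangle=\langle E_j,u\rangle+\langle R_j,u'-u\rangle$. Therefore
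\[
    \rho_j(U)\leq2\norm{E_j}_p+\Delta\frac{\norm{R_j}_p}{\norm{R}_p}.
\]
Since $p<2$, we have $(s+t)^p\leq2(s^p+t^p)$ for $s,t\geq0$. Summing over $j$
gives $\Xi\leq\price(U)\leq2(4\Delta^p+\Delta^p)=10\Delta^p$.
\end{proof}

\subsection{Counting rows and ridge rows}

From here through Section~\ref{sec:hardness}, take $q=4$ if $p\leq4/3$, and
$q=p/(p-1)$ otherwise. Then $(p,q)$ is admissible and $2<q\leq4$.

Let $\Psi$ be a formula of size $m$. The construction uses positive integers
$\Lambda,B,k$, to be chosen in Section~\ref{sec:parameters}, with $mk$ a perfect
square. Put
\[
    D=mk,\qquad N=BD.
\]
A \emph{base vector} $v=(z,(x_a)_{a\in\cT})$ consists of an anchor $z\in\R^k$ and
one vector $x_a\in\R^k$ per term. The space of base vectors has dimension
$(|\cT|+1)k\leq D$. We impose the clause equations
\begin{equation}
    \Lambda\sum_{a\in\cT_c}x_a=z
    \qquad\text{for every clause }c.
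    \label{eq:clauses}
\end{equation}

For each $\omega=(i,s)\in[\nu]\times[N]$, draw a random base vector $f_\omega$ as
follows. In the blocks $a$ with $i\in a$, its entries are uniform in
$\{\pm D^{-1/2}\}$. Its other entries are zero. All signs are independent. Note
that $f_\omega$ is rational and $\norm{f_\omega}_2\leq1$. Let $G$ be the matrix
with rows $f_\omega^\top$, and set
\[
    F=\begin{pmatrix}I\\G\end{pmatrix},
    \qquad
    \cC=\{Fv: v\text{ satisfies \eqref{eq:clauses}}\}\subseteq\R^d .
\]
Here
\begin{equation}
    D\leq d=(|\cT|+1)k+\nu N\leq2mBD.
    \label{eq:dimension}
\end{equation}
The matrix $R$ has two kinds of rows:
\begin{itemize}
    \item one \emph{counting row} $e_\omega^\top$ for each
    $\omega\in[\nu]\times[N]$;
    \item $B$ copies of the \emph{ridge row} $\Lambda e_j^\top$ for each
    coordinate $j$ of each block $x_a$.
\end{itemize}
No row of $R$ reads the anchor. The instance is $A_\Psi=A(R,\cC)$ with target
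rank $r=d-k$.

\section{Completeness and soundness}

Let $C_1,C_2,d_0$ be the absolute constants in Lemma~\ref{lem:core} below. Put
$\tau=1/(12\Lambda^2m^3)$, and assume throughout this section that
\begin{equation}
    \Lambda^p\geq4C_1^2m^2,
    \qquad
    B\geq2C_2\tau^{-3},
    \qquad
    d\geq d_0,
    \qquad
    16\,d^{1/q}\leq\tau\sqrt D.
    \label{eq:conditions}
\end{equation}
The last condition can be met because $q>2$.

\begin{theorem}[Reduction gap]
\label{thm:gap}
The instance $(A_\Psi,r)$ has the following properties.
\begin{enumerate}
    \item For every choice of the signs, some $X$ of rank at most $r$ satisfies
    \[
        \norm{A_\Psi-X}_p^p\leq2N\opt(\Psi).
    \]
    \item With probability at least $0.99$ over the signs, every $X$ of rank at
    most $r+k/2$ satisfies
    \[
        \norm{A_\Psi-X}_p^p\geq N\opt(\Psi)/80.
    \]
\end{enumerate}
\end{theorem}

\subsection{Completeness}

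\begin{lemma}[Upper bound]
\label{lem:completeness}
There is a $\{0,1\}$-matrix $E$, with at most one nonzero entry per row and at
most $2N\opt(\Psi)$ in total, such that $R-E$ vanishes on a $k$-dimensional
subspace of $\cC$.
\end{lemma}

\begin{proof}
Let $Z$ be the set of true variables in an optimal assignment. In each clause,
select one term contained in $Z$. For $z\in\R^k$, let $v(z)$ have anchor $z$,
with $x_a=z/\Lambda$ for selected terms and $x_a=0$ for the others. This vector
satisfies~\eqref{eq:clauses}, so $U=\{Fv(z):z\in\R^k\}$ is a $k$-dimensional
subspace of $\cC$.

The counting rows of variables outside $Z$ vanish on $U$, as do the ridge rows of
unselected terms. On these rows let $E$ be zero. On the $N|Z|$ other counting
rows let $E$ equal $R$. Finally, the ridge row for the $s$th coordinate of a
selected term takes the value $z_s$ on $U$. Let the corresponding row of $E$ be
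the unit vector that reads $z_s$. There are at most $mkB=N$ such rows. Thus $R-E$
vanishes on $U$, and $E$ has at most $N|Z|+N\leq2N|Z|$ nonzero entries.
\end{proof}

\subsection{The core lemma}

For a symmetric matrix $P$ on the base space, write $P_{zz}$ and $P_{aa}$ for its
diagonal blocks. The \emph{weight} of variable $i$ is
\begin{equation}
    t_i(P)=\frac1D\sum_{a\ni i}\tr P_{aa}.
    \label{eq:weight}
\end{equation}
For fixed $P$ and $\omega=(i,s)$, this is the expectation of
$f_\omega^\top Pf_\omega$. The next lemma allows $P$ to depend on the signs. It
says that, outside a small core, $FPf_\omega$ is close in $\ell_q$ to a single
spike of this height.

\begin{lemma}[Core and residual]
\label{lem:core}
There are absolute positive integers $C_1,C_2,d_0$ with the following property.
If $\tau\in(0,1)$, $d\geq d_0$, and $16\,d^{1/q}\leq\tau\sqrt D$, then with
probability at least $0.99$ both statements below hold.
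\begin{enumerate}
    \item $\norm{F}_{2\to q}\leq C_1$.
    \item For every symmetric $P$ with $0\preceq P\preceq I$, there is a core
    $K\subseteq[\nu]\times[N]$ with $|K|\leq C_2D\tau^{-3}$ such that
    \begin{equation}
        \norm{FPf_\omega-t_i(P)e_\omega}_q\leq\tau
        \qquad\text{for all }\omega=(i,s)\notin K.
        \label{eq:spike}
    \end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Since $q\leq4$, the assumptions give $\tau^2D\geq\sqrt d\geq\sqrt{d_0}$. By the
choice of $d_0$, we may therefore take $\tau^2D$ to exceed any given absolute
constant.

\emph{The operator norm.}
Fix a unit base vector $v$. As a function of the signs, $\norm{Gv}_q$ is convex
and $D^{-1/2}$-Lipschitz. By~\eqref{eq:khintchine} and Jensen's inequality, its
mean is at most $2d^{1/q}D^{-1/2}\leq1$. Choose an absolute positive integer $b$
with $c_0b^2\geq1+\ln5$. Apply Theorem~\ref{thm:concentration} at each point of a
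$1/2$-net of the unit sphere of size at most $5^D$. Except with probability
$C_0e^{-D}$, we get $\norm{Gv}_q\leq1+b$ on the net, and hence
$\norm{G}_{2\to q}\leq2+2b$. The first statement follows with $C_1=3+2b$.

\emph{One matrix $P$.}
Fix $P$ with $0\preceq P\preceq I$, and order the indices $\omega$ arbitrarily.
Let $F_{<\omega}$ consist of the identity rows of $F$ and the random rows before
$\omega$. Let $F_{>\omega}$ consist of the random rows after $\omega$. Consider
three families of events:
\begin{align*}
    \mathcal A_\omega&:\quad
    \norm{F_{<\omega}}_{2\to q}\leq C_1
    \ \text{ and }\ \norm{F_{<\omega}Pf_\omega}_q>\tau/4,\\
    \mathcal B_\omega&:\quad
    \norm{F_{>\omega}}_{2\to q}\leq C_1
    \ \text{ and }\ \norm{F_{>\omega}Pf_\omega}_q>\tau/4,\\
    \mathcal D_\omega&:\quad
    |f_\omega^\top Pf_\omega-t_i(P)|>\tau/4 .
\end{align*}

Condition on the rows before $\omega$, and suppose that
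$\norm{F_{<\omega}}_{2\to q}\leq C_1$. Then $\norm{F_{<\omega}Pf_\omega}_q$ is a
convex $C_1D^{-1/2}$-Lipschitz function of the signs of $f_\omega$. The rows of
$F_{<\omega}P$ have Euclidean norm at most one, so by~\eqref{eq:khintchine} its
mean is at most $2d^{1/q}D^{-1/2}\leq\tau/8$. By
Theorem~\ref{thm:concentration}, the conditional probability of
$\mathcal A_\omega$ is at most
\[
    \beta=C_0\exp(-c_1\tau^2D),
    \qquad c_1=\frac{c_0}{256C_1^2}.
\]
If $\norm{F_{<\omega}}_{2\to q}>C_1$, that probability is zero. In the same way,
$\mathcal B_\omega$ has probability at most $\beta$ conditional on the rows after
$\omega$.

For the third family, put $h=\norm{P^{1/2}f_\omega}_2\in[0,1]$. This is a convex
$D^{-1/2}$-Lipschitz function of the signs, and $\E h^2=t_i(P)$. Its variance is
at most $C_0/(c_0D)\leq\tau/8$, so
\[
    |h^2-t_i(P)|\leq|h^2-(\E h)^2|+\operatorname{Var}h
    \leq2|h-\E h|+\tau/8 .
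\]
Thus $\mathcal D_\omega$ forces $|h-\E h|>\tau/16$, and
$\Pr(\mathcal D_\omega)\leq\beta$.

Any $n_0$ specified events from one family occur together with probability at
most $\beta^{n_0}$. For the first family, expose the rows in increasing order.
For the second, expose them in decreasing order. The events of the third family
are independent. Since $d\leq(\tau^2D)^2$ and $\tau^2D$ is large, the probability
that at least $n_0$ events occur in some family is at most
\begin{equation}
    3(d\beta)^{n_0}\leq3\exp(-c_1\tau^2Dn_0/2).
    \label{eq:many-events}
\end{equation}

\emph{All matrices $P$.}
Put $\xi=\tau/(4C_1+4)$. The set $\{P:0\preceq P\preceq I\}$ contains a $\xi$-net,
in the spectral norm, of size at most
\[    (1+2/\xi)^{D^2}\leq\exp\bigl((8C_1+8)D^2/\tau\bigr).
\]
Take $n_0=\lceil C'D\tau^{-3}\rceil$, where $C'$ is an absolute positive integer
with $c_1C'/2\geq8C_1+9$. By~\eqref{eq:many-events} and a union bound, except
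with probability $3e^{-D^2}$, every net point has fewer than $n_0$ events in each
family. Since $D\geq\tau^2D$ is large, this event and the first statement hold
together with probability at least $0.99$. Assume that they do.

Given $P$, choose a net point $P'$ within distance $\xi$. Let $K$ be the set of
indices at which one of the three events occurs for $P'$. Then
$|K|\leq3n_0\leq C_2D\tau^{-3}$ with $C_2=6C'$. Every submatrix formed by rows of
$F$ has $2\to q$ norm at most $C_1$. For $\omega\notin K$, the failure of the
three events therefore gives
\[
    \norm{FP'f_\omega-t_i(P')e_\omega}_q\leq3\tau/4 .
\]
Replacing $P'$ by $P$ changes the left-hand side by at most
$C_1\xi+\xi=\tau/4$, which proves~\eqref{eq:spike}.
\end{proof}

\subsection{The ridge bound}

Fix signs for which both conclusions of Lemma~\ref{lem:core} hold, and a subspace
$U\subseteq\cC$ of dimension at least $k/2$. Let $P$ be the orthogonal projector
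onto $\{v:Fv\in U\}$. As $F$ is injective, $\tr P=\dim U\geq k/2$. Moreover,
$FPv\in U$ for every base vector $v$.

\begin{lemma}[Trace on the anchor]
\label{lem:ridge}
If $\price(U)\leq mN$, then $\tr P_{zz}\geq k/4$.
\end{lemma}

\begin{proof}
Let $j$ be a coordinate of some block $x_a$, with $P_{jj}>0$. The vector
$u=FPe_j\in U$ satisfies
\[
    u_j=P_{jj},
    \qquad
    \norm{u}_q\leq C_1\norm{Pe_j}_2=C_1\sqrt{P_{jj}}.
\]
Each of the $B$ ridge rows for $j$ therefore contributes at least
\[
    \bigl(\Lambda\sqrt{P_{jj}}/C_1\bigr)^p\geq\Lambda^pP_{jj}/C_1^2
\]
to the price. Here we used $P_{jj}\leq1$, $C_1\geq1$, and $p<2$. Summing over $j$,
\[
    \frac{B\Lambda^p}{C_1^2}\sum_{a\in\cT}\tr P_{aa}
    \leq\price(U)\leq mN=m^2Bk.
\]
By~\eqref{eq:conditions}, $\sum_a\tr P_{aa}\leq k/4$. The rest of the trace of $P$
lies on the anchor.
\end{proof}

\begin{lemma}[The active variables satisfy the formula]
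\label{lem:active}
If $\tr P_{zz}\geq k/4$, then setting the variables in
$Z=\{i:t_i(P)\geq3\tau\}$ to true satisfies $\Psi$.
\end{lemma}

\begin{proof}
Let $P_z$ and $P_a$ denote the block rows of $P$. Because $P$ is an orthogonal
projector, $\norm{P_z}_F^2=\tr P_{zz}$ and $\norm{P_a}_F^2=\tr P_{aa}$. Every
column of $P$ satisfies~\eqref{eq:clauses}, so
$P_z=\Lambda\sum_{a\in\cT_c}P_a$ for each clause $c$. By the triangle inequality,
some $a\in\cT_c$ has
\[
    \tr P_{aa}\geq\frac{\tr P_{zz}}{\Lambda^2m^2}\geq\frac{k}{4\Lambda^2m^2}.
\]
By~\eqref{eq:weight}, each $i\in a$ has $t_i(P)\geq1/(4\Lambda^2m^3)=3\tau$. Hence
every clause has a term contained in $Z$.
\end{proof}

\subsection{Soundness}

\begin{theorem}[Lower bound on the price]
\label{thm:soundness}
If both conclusions of Lemma~\ref{lem:core} hold, then every subspace
$U\subseteq\cC$ of dimension at least $k/2$ satisfies
$\price(U)\geq N\opt(\Psi)/8$.
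\end{theorem}

\begin{proof}
Since $\opt(\Psi)\leq m$, we may assume $\price(U)\leq mN$. By
Lemmas~\ref{lem:ridge} and~\ref{lem:active}, the set $Z$ has at least
$\opt(\Psi)\geq1$ elements. Let $K$ be the core for $P$.
By~\eqref{eq:conditions}, $|K|\leq BD/2=N/2$.

Take $\omega=(i,s)\notin K$ with $i\in Z$, and put $u=FPf_\omega\in U$.
By~\eqref{eq:spike} and $t_i(P)\geq3\tau$,
\[
    \frac{|u_\omega|}{\norm{u}_q}
    \geq\frac{t_i(P)-\tau}{t_i(P)+\tau}\geq\frac12 .
\]
The counting row of $\omega$ thus contributes at least $2^{-p}\geq1/4$. There are
at least $N|Z|-N/2\geq N|Z|/2$ such rows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
The first part combines Lemma~\ref{lem:completeness} with the first part of
Lemma~\ref{lem:kernel}. For the second, apply Theorem~\ref{thm:soundness} and the
second part of Lemma~\ref{lem:kernel}, with $k'=k/2$ and $\Xi=N\opt(\Psi)/8$. The
counting rows alone give $\norm{R}_p^p\geq\nu N\geq\Xi$, as that lemma requires.
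\end{proof}

\section{Parameter selection and hardness}
\label{sec:hardness}

\subsection{Choosing the parameters}
\label{sec:parameters}

Fix $p$ and $\gamma$. Each parameter depends only on those before it in the
sequence $m,\Lambda,\tau,B,k$.

\begin{lemma}[Parameter selection]
\label{lem:parameters}
One can compute $\Lambda,B,k$, all polynomially bounded in $m$, such that $mk$ is
a perfect square, the conditions~\eqref{eq:conditions} hold, and
$r^{1-\gamma}\leq k/2$.
\end{lemma}

\begin{proof}
Take $\Lambda=\lceil(4C_1^2m^2)^{1/p}\rceil$ and $B=2C_2\tau^{-3}$. Let $k=mj^2$,
so that $D=(mj)^2$, where the integer $j$ is large enough that
\[
    D\geq d_0,
    \qquad
    D^{1/2-1/q}\geq32mB/\tau,
    \qquad
    D^\gamma\geq4m^2B.
\]
The exponents $1/2-1/q$ and $\gamma$ are positive constants, so a fixed power of
$m$ suffices for $j$. By~\eqref{eq:dimension}, we have $d\geq d_0$ and
\[
    16\,d^{1/q}\leq32mB\,D^{1/q}\leq\tau\sqrt D,
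    \qquad
    r^{1-\gamma}\leq2mB\,D^{1-\gamma}\leq\frac{D}{2m}=\frac k2 .
    \qedhere
\]
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that an algorithm achieves~\eqref{eq:error-guarantee}
and~\eqref{eq:rank-guarantee}. Let $(\Psi,w)$ be an instance of
Theorem~\ref{thm:ds} with $\eps'=\eps/2$, and write $g=g(m)$. Construct
$(A_\Psi,r)$ with the parameters of Lemma~\ref{lem:parameters}. This takes
polynomial time, and $A_\Psi$ has $n$ rows with $d\leq n\leq m^{O(1)}$. The ratio
$\alpha=2^{(\log n)^{1-\eps}}$ therefore satisfies $g\geq1000\alpha^p$ once $m$
exceeds a constant. Smaller formulas are solved by exhaustive search.

Run the algorithm to obtain $X$. Compute its rank exactly, and estimate
$\norm{A_\Psi-X}_p^p/g$ within a factor of $3/2$. Accept if $\rank X\leq r+k/2$
and the estimate is less than $wN/160$.

Suppose that $\opt(\Psi)\leq w$. With probability at least $2/3$ the algorithm
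meets its guarantees. In that event $\rank X\leq r+k/2$, and
Theorem~\ref{thm:gap} gives
\[
    \norm{A_\Psi-X}_p^p\leq2\alpha^pwN\leq gwN/500 ,
\]
so we accept. Suppose instead that $\opt(\Psi)>gw$. With probability at least
$0.99$, every matrix of rank at most $r+k/2$ has
$\norm{A_\Psi-X}_p^p>gwN/80$. We then reject, whatever the algorithm returns.
This places an NP-hard promise problem in BPP, contrary to the assumption.
\end{proof}

The structural statement after Theorem~\ref{thm:main} follows from
Lemma~\ref{lem:completeness}. The argument also covers the usual smooth
substitute for the $\ell_1$ loss.

\begin{corollary}[Huber loss]
Let $H(t)=t^2/2$ for $|t|\leq1$, and $H(t)=|t|-1/2$ otherwise.
Theorem~\ref{thm:main} remains true when $\norm{E}_p$ is replaced by
$\sum_{i,j}H(E_{ij})$.
\end{corollary}

\begin{proof}
Use the reduction for $p=1$, run the algorithm on $nd\,A_\Psi$, and divide its
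output by $nd$ to obtain $X$. Since $|t|-1\leq H(t)\leq|t|$, a successful run on a
YES instance gives
\[
    \norm{A_\Psi-X}_1\leq2\alpha wN+1\leq3\alpha wN\leq gwN/333 .
\]
The same test accepts, and the analysis of NO instances is unchanged.
\end{proof}

\section{Proportional rank slack}
\label{sec:slack}

In this section $(p,q)=(1,\infty)$. Given $\alpha\geq1$, fix an integer
$\ell>(480\alpha)^2$ and put $\eta=2^{-15}\ell^{-11}$. Let $\delta$ be supplied by
Hypothesis~\ref{hyp:sse}, and consider an instance $W$ with $k=\delta|V|\geq2$.

A \emph{random star} is the set $T=\{i_1,\ldots,i_\ell\}$ obtained by choosing a
uniform center $i_0\in V$ and then drawing $i_1,\ldots,i_\ell$ independently from
row $i_0$ of $W$. Each $i_j$ is uniformly distributed.

\subsection{Cores larger than the promised volume}

The NO promise concerns sets of size $k$, while the core below can have size
$\ell^2k$. The first lemma bridges this difference. It is the random-subset
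argument in the core lemma of~\cite{lmw}.

\begin{lemma}[Larger sets]
\label{lem:larger}
In a NO instance, if $L\geq1$ and $|S|\leq Lk$, then $I(S)\leq2L^2\eta k$.
\end{lemma}

\begin{proof}
If $|S|\leq k$, enlarge $S$ to size $k$, which cannot decrease $I(S)$. Otherwise,
a uniform $k$-subset $S'$ of $S$ contains any given pair of vertices, distinct or
not, with probability at least $k(k-1)/|S|^2\geq1/(2L^2)$. Hence
$\eta k\geq\E I(S')\geq I(S)/(2L^2)$.
\end{proof}

\begin{lemma}[Fractional sets]
\label{lem:fractional}
In a NO instance, every $f:V\to[0,1]$ with $k/2\leq\sum_if(i)\leq k$ satisfies
\[
    \E_T\max_{i\in T}\sqrt{f(i)}\geq\ell\delta/8 .
\]
\end{lemma}

\begin{proof}
Define the core $K=\{i:f(i)\geq\ell^{-2}\}$, so that $|K|\leq\ell^2k$. On the
residual $V\setminus K$ we have $\sqrt f\geq\ell f$. If the residual carries mass
at least $k/4$, then already $\E\sqrt{f(i_1)}\geq\ell\delta/4$.

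Assume therefore that $\sum_{i\in K}f(i)\geq k/4$. Put $\theta=1/(16\ell^3)$ and
$K'=\{i:(W\one_K)_i>\theta\}$. The entries of $W\one_K$ lie in $[0,1]$ and sum to
$|K|$, so $|K\cup K'|\leq2\ell^2k/\theta$. By Lemma~\ref{lem:larger},
\[
    \norm{W\one_K}_2^2
    \leq\theta|K|+I(K\cup K')
    \leq\theta\ell^2k+\frac{8\ell^4\eta k}{\theta^2}
    =\frac{k}{8\ell}.
\]
Thus two given leaves of the star both lie in $K$ with probability at most
$\delta/(8\ell)$. Pointwise,
\[
    \max_{i\in T}\sqrt{f(i)}
    \geq\sum_{j=1}^{\ell}f(i_j)\one[i_j\in K]
       -\sum_{1\leq j<j'\leq\ell}\one[i_j,i_{j'}\in K].
\]
The right-hand side has expectation at least
$\ell\delta/4-\ell\delta/16\geq\ell\delta/8$.
\end{proof}

\subsection{The reduction}

\begin{proof}[Proof of Theorem~\ref{thm:slack}]
Sample $\lceil\delta^{-2}\rceil|V|$ independent stars. By Hoeffding's inequality
and a union bound, the following holds except with probability
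$2^{|V|+1}e^{-2|V|}$. For every $S\subseteq V$, the fraction of sampled stars that
meet $S$ is within $\delta$ of the probability that a random star does. Assume
this event. Integrating over level sets shows that, for every $h:V\to[0,1]$, the
sample average of $\max_Th$ is within $\delta$ of its expectation.

Given $x\in\R^V$, introduce a coordinate $y_{T,\sigma}$ for each sampled star $T$
and each $\sigma\in\{\pm1\}^\ell$. It is the sum of the entries of $x$ at the
distinct vertices of $T$, listed in increasing order and multiplied by
$\sigma_1,\ldots,\sigma_{|T|}$. There are $J=2^\ell\lceil\delta^{-2}\rceil|V|$ such
coordinates. Let $\cC\subseteq\R^d$, with $d=|V|+J$, consist of all the resulting
vectors $u(x)=(x,y)$. By Cauchy--Schwarz,
\begin{equation}
    \norm{u(x)}_\infty\leq\sqrt\ell\,\norm{x}_2 .
    \label{eq:star-norm}
\end{equation}
Let $R$ have one unit row for each $y$-coordinate. Set $A=A(R,\cC)$, $r=d-k$, and
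$c=k/(2d)$. The constant $c$ depends only on $\alpha$, and $(1+c)r\leq d-k/2$.

\emph{Completeness.}
Let $S$ be the set promised in the YES case. A star can meet $S$ only if its
center is in $S$ or one of its $\ell$ edges enters $S$ from outside. This has
probability at most $\delta+\ell\eta\delta\leq2\delta$. Hence at most $3\delta J$
rows of $R$ are nonzero on the $k$-dimensional subspace
$\{u(x):x\text{ is supported on }S\}$. Replacing those rows by zero, we obtain
from Lemma~\ref{lem:kernel} that
\[
    \min_{\rank Y\leq r}\norm{A-Y}_1\leq3\delta J .
\]

\emph{Soundness.}
Consider a NO instance and a subspace $U\subseteq\cC$ of dimension at least $k/2$.
Passing to a smaller subspace cannot increase the price, so assume
$\dim U=\lceil k/2\rceil$. Let $P$ be the orthogonal projector onto
$\{x:u(x)\in U\}$, and put $f(i)=P_{ii}$. Then $f$ satisfies the assumptions of
Lemma~\ref{lem:fractional}.

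Take a sampled star $T$ and a vertex $i\in T$ with $f(i)>0$. The vector $x=Pe_i$
has $x_i=f(i)$ and $\norm{x}_2=\sqrt{f(i)}$. Jensen's inequality, applied to all
signs but the one multiplying $x_i$, gives $\E_\sigma|y_{T,\sigma}|\geq f(i)$.
By~\eqref{eq:star-norm}, the $2^\ell$ rows of $T$ have average price at least
$\sqrt{f(i)/\ell}$. Choosing the best $i$ in each star and applying
Lemma~\ref{lem:fractional}, we find
\[
    \price(U)\geq\frac{J}{\sqrt\ell}\Bigl(\frac{\ell\delta}{8}-\delta\Bigr)
    \geq\frac{\sqrt\ell\,\delta J}{16}.
\]
The last quantity is at most $J=\norm{R}_1$, because $\delta\leq\eta$. By
Lemma~\ref{lem:kernel}, every $X$ of rank at most $(1+c)r$ satisfies
\[
    \norm{A-X}_1\geq\frac{\sqrt\ell\,\delta J}{160}>3\alpha\delta J .
\]

Now run the supposed algorithm twice, and accept if some output has rank at most
$(1+c)r$ and error at most $3\alpha\delta J$. A YES instance is accepted with
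probability at least $8/9-o(1)$, and a NO instance with probability $o(1)$.
Graphs of bounded size are handled by exhaustive search. This contradicts
Hypothesis~\ref{hyp:sse}.
\end{proof}

\begin{thebibliography}{BDG$^+$77}

\bibitem[BBB$^+$19]{ban}
F.~Ban, V.~Bhattiprolu, K.~Bringmann, P.~Kolev, E.~Lee, and D.~P. Woodruff.
A PTAS for $\ell_p$-low rank approximation. In \emph{SODA}, 2019.
arXiv:1807.06101.

\bibitem[BD13]{bd}
J.~P. Brooks and J.~H. Dul\'a.
The $L_1$-norm best-fit hyperplane problem.
\emph{Applied Mathematics Letters}, 26(1), 2013.

\bibitem[BDG$^+$77]{bdgjn}
G.~Bennett, L.~E. Dor, V.~Goodman, W.~B. Johnson, and C.~M. Newman.
On uncomplemented subspaces of $L_p$, $1<p<2$.
\emph{Israel Journal of Mathematics}, 26, 1977.

\bibitem[CGK$^+$17]{chier}
F.~Chierichetti, S.~Gollapudi, R.~Kumar, S.~Lattanzi, R.~Panigrahy, and D.~P.
Woodruff. Algorithms for $\ell_p$ low-rank approximation. In \emph{ICML}, 2017.

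\bibitem[DS04]{ds}
I.~Dinur and S.~Safra.
On the hardness of approximating label-cover.
\emph{Information Processing Letters}, 89(5), 2004.

\bibitem[Glu81]{gluskin}
E.~D. Gluskin.
Diameter of the Minkowski compactum is approximately equal to $n$.
\emph{Functional Analysis and Its Applications}, 15(1), 1981.

\bibitem[GV18]{gv}
N.~Gillis and S.~A. Vavasis.
On the complexity of robust PCA and $\ell_1$-norm low-rank matrix approximation.
\emph{Mathematics of Operations Research}, 43(4), 2018.

\bibitem[Led01]{ledoux}
M.~Ledoux. \emph{The Concentration of Measure Phenomenon}.
American Mathematical Society, 2001.

\bibitem[LMW26]{lmw}
H.~Lin, V.~Mirrokni, and D.~P. Woodruff.
The condition-number barrier in sparse least squares. arXiv:2608.02588, 2026.

\bibitem[MW21]{mw}
A.~V. Mahankali and D.~P. Woodruff.
Optimal $\ell_1$ column subset selection and a fast PTAS for low rank
approximation. In \emph{SODA}, 2021. arXiv:2007.10307.

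\bibitem[RS10]{rs}
P.~Raghavendra and D.~Steurer.
Graph expansion and the Unique Games Conjecture. In \emph{STOC}, 2010.

\bibitem[RST12]{rst}
P.~Raghavendra, D.~Steurer, and M.~Tulsiani.
Reductions between expansion problems. In \emph{CCC}, 2012. arXiv:1011.2586.

\bibitem[SWZ17]{swz}
Z.~Song, D.~P. Woodruff, and P.~Zhong.
Low rank approximation with entrywise $\ell_1$-norm error. In \emph{STOC}, 2017.

\bibitem[Tal95]{talagrand}
M.~Talagrand.
Concentration of measure and isoperimetric inequalities in product spaces.
\emph{Publications Math\'ematiques de l'IH\'ES}, 81, 1995.

\end{thebibliography}

\end{document}
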